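\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={425pt,650pt},centering]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\BUC}{{\rm BUC\,}}
\newcommand{\Lip}{{\rm Lip\,}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\gam}{\gamma}
\newcommand{\del}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ol}{\overline}

\begin{document}

\title[The two-scale expansion]{The two-scale expansion in periodic homogenization of Hamilton-Jacobi equations: the convex setting}
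\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u^\ep$ and $u$ be the viscosity solutions of
\[
{\rm (C)_\ep}\qquad u^\ep_t+H\left(\frac x\ep,Du^\ep\right)=0\ \text{ in }\R^n\times(0,\infty),\qquad u^\ep(\cdot,0)=g,
\]
and of the effective problem
\[
{\rm (C)}\qquad u_t+\ol H(Du)=0\ \text{ in }\R^n\times(0,\infty),\qquad u(\cdot,0)=g,
\]
where $H$ is continuous, periodic, coercive and convex, and $g$ is bounded and Lipschitz. The optimal estimate $u^\ep-u=O(\ep)$ is known. We identify the term of order $\ep$.

If $H$ is strictly convex and $g$ is $C^1$ or semiconcave, then in every dimension, for every $t>0$ and almost every $x$,
\[
u^\ep(x,t)=u(x,t)+\ep\,v_{x,t}\left(\frac x\ep\right)+o(\ep),
\]
where $v_{x,t}$ is a solution of the cell problem at $p=Du(x,t)$, selected by a variational formula. The lower bound holds for all convex $H$ and all Lipschitz $g$. For smooth Tonelli Hamiltonians, $g\in C^1$ and $n\le3$, the expansion holds wherever $u$ is differentiable. Without strict convexity, we obtain an expansion with a time-dependent corrector for almost every value of $Du$. An example shows that $v_{x,t}$ is in general not determined by $Du(x,t)$.
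\end{abstract}

\maketitle

\section{Introduction}

We begin by recalling the setting. Throughout, $g\in\BUC(\R^n)\cap\Lip(\R^n)$, and $H=H(y,p)\in C(\R^n\times\R^n)$ has the following properties.
\begin{itemize}
\item[(H1)] $H$ is $\Z^n$-periodic in $y$.
\item[(H2)] $H(y,p)\to\infty$ as $|p|\to\infty$, uniformly in $y\in\T^n=\R^n/\Z^n$.
\item[(H3)] $H$ is convex in $p$.
\end{itemize}
By the theorem of Lions, Papanicolaou and Varadhan \cite{LPV}, the solutions $u^\ep$ of (C)$_\ep$ converge locally uniformly to the solution $u$ of (C). Here $\ol H(p)$ is the only constant for which the cell problem
\[
{\rm (E)}_p\qquad H(y,p+Dv)=\ol H(p)\quad\text{in }\T^n
\]
has a viscosity solution. The formal basis of this theory is the ansatz
\begin{equation}\label{ansatz}
u^\ep(x,t)=u(x,t)+\ep v\left(\frac x\ep,Du(x,t)\right)+o(\ep),
\end{equation}
where $v(\cdot,p)$ solves (E)$_p$. The aim of this paper is to determine in what form \eqref{ansatz} is true. There are three difficulties.
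\begin{itemize}
\item[(1)] The function $u$ is usually not $C^1$.
\item[(2)] There may be no continuous selection $p\mapsto v(\cdot,p)$.
\item[(3)] Solutions of (E)$_p$ are not unique, even up to constants, and the ansatz does not say which one to use.
\end{itemize}

Mitake, Tran and Yu \cite{MTY} pointed to (1) and (2) as obstructions to proving \eqref{ansatz}, and estimated the size of $u^\ep-u$ by other means. Improving in the convex case on the rate $O(\ep^{1/3})$ of \cite{CDI}, they showed that $u^\ep-u\ge-C\ep$. They also showed that $u^\ep(x,t)-u(x,t)=O(\ep)$ if $\|g\|_{C^2}<\infty$ and $Du(x,t)$ belongs to
\[
S=\{p\in\R^n:\ \ol H\text{ is twice differentiable at }p\}.
\]
Cooperman \cite{Co} then obtained the rate $O(\ep|\log\ep|)$. Finally Tran and Yu \cite{TY}, using a curve cutting lemma of Burago \cite{Bu}, proved that $\|u^\ep-u\|_{L^\infty}\le C\ep$ under (H1)--(H3). This order is optimal by \cite[Proposition 4.3]{MTY}. Their method has since been carried to other equations; see for instance \cite{HJ,MNT,DEHZ}. For viscous equations, whose correctors are unique up to constants, see \cite{KL} for expansions in a smooth regime and \cite{LTY} for almost everywhere rates. To our knowledge, the asymptotic behavior of the bounded quotient $(u^\ep-u)/\ep$ has not been determined before for first order equations in this generality.

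\subsection{Main results}
We may assume that $H$ is superlinear in $p$ (see Section \ref{sec:set}). Let $L$ and $\ol L$ be the Legendre transforms of $H$ and $\ol H$. The Hopf-Lax formula reads
\begin{equation}\label{HL}
u(x,t)=\min_{q\in\R^n}\{g(x-tq)+t\ol L(q)\}.
\end{equation}
Let $Q(x,t)$ be the compact set of minimizers. If the spatial gradient $p=Du(x,t)$ exists, then $Q(x,t)\subset\partial\ol H(p)$ (Lemma \ref{lem:HL}).

A \emph{curve} is an absolutely continuous map $\gam:[0,T]\to\T^n$ with finite action $A(\gam)=\int_0^TL(\gam,\dot\gam)\,ds$. We write $T(\gam)=T$ and
\[
\Delta(\gam)=\int_0^T\dot\gam\,ds,\qquad \rho(\gam)=\frac{\Delta(\gam)}{T},\qquad A_p(\gam)=A(\gam)-p\cdot\Delta(\gam)+T\ol H(p).
\]
The distance in $\T^n$ is written $|a-b|$. Our corrector is a variant of the Peierls barrier, with free initial point and constrained mean velocity.

\begin{defn}\label{def:v}
For $p\in\R^n$ and a nonempty compact set $Q\subset\partial\ol H(p)$, let
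\[
v(y;p,Q)=\lim_{r\to0+}\inf\left\{A_p(\gam):\ T(\gam)\ge\tfrac1r,\ |\gam(T(\gam))-y|\le r,\ \dist(\rho(\gam),Q)\le r\right\}.
\]
If $Du(x,t)$ exists, let $v_{x,t}=v(\,\cdot\,;Du(x,t),Q(x,t))$.
\end{defn}

Lemma \ref{lem:v} shows that $v(\cdot;p,Q)$ solves (E)$_p$. In the statements below, $o(\ep)$ refers to the full limit $\ep\to0+$ with $(x,t)$ fixed. We shall sometimes assume:
\begin{itemize}
\item[(H4)] $H$ is strictly convex in $p$.
\item[(G)] $g\in C^1(\R^n)$, or $g-C|x|^2$ is concave for some $C$.
\end{itemize}

\subsubsection*{All dimensions}

\begin{thm}\label{thm:main}
Assume {\rm (H1)--(H3)}, and fix $t>0$.

{\rm (i)} For almost every $x\in\R^n$,
\begin{equation}\label{lower}
u^\ep(x,t)\ge u(x,t)+\ep v_{x,t}\left(\frac x\ep\right)-o(\ep).
\end{equation}

{\rm (ii)} Assume also {\rm (H4)} and {\rm (G)}. Whenever $Du(x,t)$ exists,
\begin{equation}\label{upper}
u^\ep(x,t)\le u(x,t)+\ep v_{x,t}\left(\frac x\ep\right)+o(\ep).
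\end{equation}
Consequently, for almost every $x\in\R^n$,
\begin{equation}\label{expansion}
u^\ep(x,t)=u(x,t)+\ep v_{x,t}\left(\frac x\ep\right)+o(\ep).
\end{equation}
\end{thm}

\begin{rem}
No smoothness of $H$ is required, and nothing is assumed about $\ol H$ or the Aubry sets. The exceptional set is a null set of points $x$, not of momenta $p$. This matters because $Du$ can take values in $\R^n\setminus S$ on an open set.

If (H4) holds and $\ol H$ is differentiable at $p=Du(x,t)$, then $v_{x,t}$ depends on $p$ only. It is the limit as $s\to\infty$ of the solution $w_p$ of
\begin{equation}\label{wp}
w_s+H(y,p+Dw)=\ol H(p)\ \text{ in }\T^n\times(0,\infty),\qquad w(\cdot,0)=0
\end{equation}
(see Remark \ref{rem:limit}). In that case \eqref{expansion} is exactly \eqref{ansatz}.
\end{rem}

\subsubsection*{Hamiltonians that are not strictly convex}
Without (H4), the first order term may oscillate in $t/\ep$. The next result covers, for instance, $H=a(y)|p|$.

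\begin{thm}\label{thm:convex}
Assume {\rm (H1)--(H3)}. There is a set $S_0\subset S$ of full measure in $\R^n$, depending only on $H$, with the following property. If {\rm (G)} holds, $t>0$, $u(\cdot,t)$ has a second order Taylor expansion at $x$, and $p=Du(x,t)\in S_0$, then
\begin{equation}\label{expansion2}
u^\ep(x,t)=u(x,t)+\ep w_p\left(\frac x\ep,\frac t\ep\right)+o(\ep).
\end{equation}
\end{thm}

If $\|g\|_{C^2}<\infty$, then $u(\cdot,t)$ is semiconcave and has such an expansion almost everywhere. Thus, up to null sets of $x$ and $p$, the hypotheses that give the bound $O(\ep)$ in \cite[Theorem 1.1(ii)]{MTY} already give the exact first order term.

\subsubsection*{Dimensions at most three}

\begin{thm}\label{thm:3d}
Let $n\le3$. Assume that $H\in C^4(\T^n\times\R^n)$ is superlinear with $D_p^2H>0$, and that $g\in C^1(\R^n)$. Then \eqref{expansion} holds at every $(x,t)\in\R^n\times(0,\infty)$ at which $Du(x,t)$ exists.
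\end{thm}

\subsubsection*{Failure of the classical ansatz}
In Section \ref{sec:ex} we give smooth $H$ and $g$ for which $Du=0$ on two open sets that carry different correctors. So the dependence on $Q(x,t)$ cannot be removed. We also show that \eqref{expansion} can fail on a set of positive measure if (H4) or (G) is dropped.

\begin{rem}
Unlike the estimate of \cite{TY}, our remainders are pointwise, and we give no rate for them. We do not know whether Theorem \ref{thm:3d} holds for $n\ge4$. Without (H4), we do not identify the first order term where $Du\notin S_0$.
\end{rem}

\subsection*{Organization of the paper}
Section \ref{sec:main} contains the basic facts and the proof of Theorem \ref{thm:main}. The lower bound rests on a stability property of the Hopf-Lax formula (Proposition \ref{prop:stable}). The upper bound develops the idea, due to \cite{Bu,TY}, of cutting a curve and reassembling its pieces. There each junction costs $O(1)$, whereas Proposition \ref{prop:insert} makes the total cost arbitrarily small. Theorems \ref{thm:convex} and \ref{thm:3d} are proved in Sections \ref{sec:convex} and \ref{sec:3d}, and the examples are in Section \ref{sec:ex}. The Appendix contains three auxiliary lemmas.

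\section{Setting, simplifications and proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Setting and simplifications}\label{sec:set}
Let $M\ge\|Dg\|_{L^\infty}$ be an integer. There is $C_0$ bounding $|Du^\ep|$ and, for $|p|\le M+1$, also $|p+Dw_p|$ and $|p+D\phi|$ for all solutions $\phi$ of (E)$_p$. If $H$ is not superlinear, we add $(\max\{|p|-C_0,0\})^2$ to it. This preserves (H1)--(H4), $u^\ep$ and $u$, as well as $\ol H(p)$ and $w_p$ for $|p|\le M+1$. Then $L$ and $\ol L$ are finite and continuous, and they are convex and superlinear in the velocity.

We use the following standard facts; see \cite{Tr,DS}. First,
\begin{equation}\label{oc}
u^\ep(x,t)=\min\left\{g(x-\ep\Delta(\gam))+\ep A(\gam):\ T(\gam)=t/\ep,\ \gam\text{ ends at }x/\ep\right\},
\end{equation}
and
\begin{equation}\label{Lbar}
\ol L(q)=\lim_{T\to\infty}T^{-1}\min\{A(\gam):\ T(\gam)=T,\ \rho(\gam)=q\}.
\end{equation}
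The solution semigroup of the equation in \eqref{wp} is
\[
\cS_\tau\phi(y)=\min\{\phi(\gam(0))+A_p(\gam):\ T(\gam)=\tau,\ \gam(\tau)=y\}.
\]
Fix a solution $\phi_p$ of (E)$_p$ for each $p$. Every curve satisfies
\begin{equation}\label{dom}
A_p(\gam)\ge\phi_p(\gam(T))-\phi_p(\gam(0))\ge-C.
\end{equation}
Constants $C$ are uniform for $p$ in bounded sets. By comparison with $\phi_p$, we have $|w_p|\le C$. Define the \emph{excess} of $\gam$ relative to $p$ by
\[
e=L(\gam,\dot\gam)-p\cdot\dot\gam+\ol H(p)-(\phi_p\circ\gam)'.
\]
Applying \eqref{dom} to subarcs and using superlinearity, we get
\begin{equation}\label{excess}
e\ge\max\{0,|\dot\gam|-C\}\ \text{ a.e.},\qquad\int_0^Te\,ds\le A_p(\gam)+C.
\end{equation}
Moreover,
\begin{equation}\label{rot}
T(\gam_j)\to\infty,\quad \sup_jA_p(\gam_j)<\infty\quad\Longrightarrow\quad\dist(\rho(\gam_j),\partial\ol H(p))\to0.
\end{equation}
Indeed, $\rho(\gam_j)$ is bounded by \eqref{excess}, and for each $p'$ the quantity
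\[
A_{p'}(\gam_j)-A_p(\gam_j)=T(\gam_j)\left[\ol H(p')-\ol H(p)-(p'-p)\cdot\rho(\gam_j)\right]
\]
is bounded below.

A \emph{segment} from $a$ to $b$ in $\T^n$ is a shortest path with unit speed. It has $|A_p|\le C|a-b|$. The Ma\~n\'e potential
\[
d_p(a,b)=\inf\{A_p(\gam):\ \gam\text{ goes from }a\text{ to }b\}
\]
satisfies the triangle inequality and $|d_p(a,b)|\le C|a-b|$. Given $p$ and $\del>0$, there is $R_\del$ such that any $a$ can be joined to any $b$ by a curve with
\begin{equation}\label{return}
T(\gam)+|\Delta(\gam)|\le R_\del,\qquad A_p(\gam)\le d_p(a,b)+\del.
\end{equation}
To see this, choose almost optimal curves between the points of a fine finite net and add segments.

\begin{lem}\label{lem:HL}
Suppose that $p=Du(x,t)$ exists and $q\in Q(x,t)$. Then $q\in\partial\ol H(p)$, and for $0\le s<t$ the vector $p$ belongs to the subdifferential of $u(\cdot,s)$ at $x-(t-s)q$. Under {\rm (G)}, $g$ is differentiable at $x-tq$ with gradient $p$.
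\end{lem}

\begin{proof}
The inequalities
\begin{align*}
u(x+\eta,t)&\le g(x-tq)+t\ol L(q+\eta/t),\\
u(x+\eta,t)&\le u(x+\eta-(t-s)q,s)+(t-s)\ol L(q)
\end{align*}
are equalities at $\eta=0$. The first gives $p\in\partial\ol L(q)$, and the second gives the assertion on $u(\cdot,s)$. For the last assertion take $s=0$, and recall that a semiconcave function is differentiable wherever its subdifferential is nonempty.
\end{proof}

Given $p$ and $Q$, call a sequence of curves \emph{admissible for $y$} if $T(\gam_j)\to\infty$, the endpoints tend to $y$, and $\dist(\rho(\gam_j),Q)\to0$. Then $v(y;p,Q)$ is the least value of $\liminf A_p(\gam_j)$ over admissible sequences. It is the limit along some such sequence, which we call \emph{optimal}.

\begin{lem}\label{lem:v}
The function $v=v(\cdot;p,Q)$ is a Lipschitz viscosity solution of {\rm (E)$_p$}.
\end{lem}

\begin{proof}
By \eqref{dom}, $v\ge-C$. Let $q\in Q$. By \eqref{Lbar}, there are curves with durations $T_j\to\infty$, $\rho(\gam_j)=q$ and $A_p(\gam_j)=o(T_j)$. Fix $T$, and apply Lemma \ref{lem:cut} with $\lambda=T/T_j$ and $f=(1,\dot\gam_j,L(\gam_j,\dot\gam_j))$. For large $j$ we get at most $n+3$ arcs with total duration $T$, total displacement $Tq$ and total $A_p$ at most $1$. Join them to one another, and then to $y$, by segments. Letting $T\to\infty$ gives $v(y)\le C$.

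Let $\xi$ be a curve of duration $\tau$. Appending a short segment and $\xi$ to an optimal sequence for $\xi(0)$ gives $v(\xi(\tau))\le v(\xi(0))+A_p(\xi)$. So $v$ is Lipschitz and $v\le\cS_\tau v$.

Conversely, split the curves of an optimal sequence for $y$ into $\gam_j'$ followed by $\gam_j''$, with $T(\gam_j'')=\tau$. We may assume that the junction points $z_j$ converge to some $z$. By \eqref{excess}, $\Delta(\gam_j'')$ is bounded, so $(\gam_j')$ is admissible for $z$. Since $v$ and $\cS_\tau v$ are continuous,
\[
v(y)\ge\liminf_{j}\,[v(z_j)+A_p(\gam_j'')]\ge\cS_\tau v(y).
\]
Thus $v=\cS_\tau v$ for all $\tau>0$.
\end{proof}

\subsection{The lower bound}
For a nonempty compact set $G\subset\R^n$, put
\[
L_G(q)=\max_{p\in G}\{p\cdot q-\ol H(p)\}\le\ol L(q).
\]
The next proposition replaces the missing continuity of correctors in $p$. It says that, almost everywhere on $\{Du\in G\}$, the momenta outside $G$ can nearly be ignored.

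\begin{prop}\label{prop:stable}
Let $t>0$, $\theta\in(0,1)$ and $\ell=(1-\theta)L_G+\theta\ol L$. For almost every $x$ with $Du(x,t)\in G$, there is a neighborhood of $Q(x,t)$ on which
\[
g(x-tq)+t\ell(q)\ge u(x,t).
\]
\end{prop}

\begin{proof}
For $r>0$, set
\[
\ell_r=\max\{\ell,\ol L-r\},\qquad u_r(x)=\min_q\{g(x-tq)+t\ell_r(q)\}.
\]
The function $\ell_r$ is convex and superlinear. If $Du(x,t)\in G$, then $\ell=\ol L$ on $Q(x,t)$ by Lemma \ref{lem:HL}, so $\ell_r=\ell$ near $Q(x,t)$. It is therefore enough to show that the Borel set
\[
\{x:\ Du(x,t)\in G,\ u_r(x)<u(x,t)\text{ for all }r>0\}
\]
is null. Let $X$ be a compact subset of it. For $r\ge0$, define
\[
\Sigma_r=\left\{(x-(t-s)q,s):\ x\in X,\ 0\le s\le t,\ g(x-tq)+t\ol L(q)\le u(x,t)+tr\right\}.
\]
These compact sets decrease to $\Sigma_0$ as $r\to0$, so $|\Sigma_r\setminus\Sigma_0|\to0$. By Lemma \ref{lem:HL}, $Du\in G$ at each point of $\Sigma_0$ where $u$ is differentiable.

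Fix $r>0$. Mollify $\ell_r$ with an even kernel and add a small multiple of $|q|^2$. Since $X$ is compact, this gives a smooth $\tilde\ell\ge\ell_r$ with $D^2\tilde\ell>0$ such that
\[
\tilde u(x):=\min_q\{g(x-tq)+t\tilde\ell(q)\}<u(x,t)\qquad\text{for all }x\in X.
\]
Let $q(x)$ be the minimizer, which is unique for almost every $x$, and let $\Phi_s(x)=x-(t-s)q(x)$. By Lemma \ref{lem:jac} and Fubini's theorem, for almost every $x\in X$ the function $u$ is differentiable at $(\Phi_s(x),s)$ for almost every $s\in(0,t)$.

Fix such an $x$. Write $q=q(x)$, $p(s)=Du(\Phi_s(x),s)$ and $\kappa=\ol L(q)-L_G(q)$. By the chain rule and (C),
\begin{align*}
\int_0^t\left[\ol L(q)+\ol H(p(s))-p(s)\cdot q\right]ds&=g(x-tq)+t\ol L(q)-u(x,t)\\
&<t\,[\ol L(q)-\ell_r(q)]=t\min\{(1-\theta)\kappa,\,r\}.
\end{align*}
The integrand is nonnegative. Hence $\kappa>0$, and $(\Phi_s(x),s)\in\Sigma_r$ for all $s\in[0,t]$. When $(\Phi_s(x),s)\in\Sigma_0$, we have $p(s)\in G$, and the integrand is at least $\kappa$. The set of such $s$ therefore has measure less than $(1-\theta)t$. It follows that
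\[
\left|\{s\in[\theta t/2,t]:\ (\Phi_s(x),s)\in\Sigma_r\setminus\Sigma_0\}\right|\ge\theta t/2.
\]
Integrating over $X$ and using Lemma \ref{lem:jac} again, we obtain
\[
\frac{\theta t}2\,|X|\le\left(\frac2\theta\right)^n|\Sigma_r\setminus\Sigma_0|.
\]
Letting $r\to0$ gives $|X|=0$.
\end{proof}

\begin{proof}[Proof of the lower bound \eqref{lower}]
Consider the countably many classes
\[
\Gamma=\{\gam:\ T(\gam)\ge k,\ \gam\text{ ends in }U,\ \rho(\gam)\in O\},
\]
where $k\in\N$, and $U\subset\T^n$, $O\subset\R^n$ are finite unions of open balls with rational centers and radii. For rational $c$, the set
\[
G(\Gamma,c)=\{p:\ |p|\le M,\ A_p(\gam)\ge c\text{ for all }\gam\in\Gamma\}
\]
is compact. For almost every $x$, the gradient $p=Du(x,t)$ exists, and the conclusion of Proposition \ref{prop:stable} holds for all rational $\theta\in(0,1)$ and all sets $G(\Gamma,c)$ containing $p$. Fix such an $x$.

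Since $v_{x,t}$ is continuous, it suffices to consider $\ep_j\to0$ with $x/\ep_j\to y$ in $\T^n$, and to show that
\begin{equation}\label{goal}
\liminf_{j\to\infty}\frac{u^{\ep_j}(x,t)-u(x,t)}{\ep_j}\ge v_{x,t}(y).
\end{equation}
Let $\gam_j$ be minimizers in \eqref{oc}. By superlinearity, $q_j=\rho(\gam_j)$ is bounded. As in \cite{MTY}, using \eqref{dom} with a momentum in $\partial\ol L(q_j)$ gives
\begin{equation}\label{crude}
\ep_jA(\gam_j)\ge t\ol L(q_j)-C\ep_j.
\end{equation}
Since $u^{\ep_j}(x,t)\to u(x,t)$, it follows that $\dist(q_j,Q(x,t))\to0$.

Let $c<v_{x,t}(y)$ be rational. By Definition \ref{def:v}, there is a class $\Gamma$ with $y\in U$, $Q(x,t)\subset O$ and $p\in G:=G(\Gamma,c)$. For large $j$ we have $\gam_j\in\Gamma$, so $A_{p'}(\gam_j)\ge c$ for every $p'\in G$. This means that
\begin{equation}\label{fine}
\ep_jA(\gam_j)\ge tL_G(q_j)+c\ep_j.
\end{equation}
Combine \eqref{crude} and \eqref{fine} with weights $\theta$ and $1-\theta$. For large $j$, Proposition \ref{prop:stable} yields
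\begin{align*}
u^{\ep_j}(x,t)&\ge g(x-tq_j)+t\ell(q_j)+\ep_j[(1-\theta)c-C\theta]\\
&\ge u(x,t)+\ep_j[(1-\theta)c-C\theta].
\end{align*}
Let $j\to\infty$, then $\theta\to0$ and $c\to v_{x,t}(y)$. This proves \eqref{goal}.
\end{proof}

\subsection{The upper bound}
We show that a value of the action reached along one sequence of scales is almost reached at every scale, with a bounded error in duration and displacement. Until Section \ref{sec:3d}, only the case $p_j=p$ is needed.

\begin{prop}\label{prop:insert}
Suppose that $p_j\to p$ and $d_{p_j}\to d_p$ uniformly. Let $\gam_j$ be curves with durations $T_j\to\infty$ such that
\[
\gam_j(T_j)\to y,\qquad\rho(\gam_j)\to q,\qquad A_{p_j}(\gam_j)\to\beta\in\R.
\]
For every $\del>0$ there is $R$ with the following property. For every $T>0$, there is a curve $\xi$ from one of the points $\gam_j(0)$ to $y$ such that
\[
T\le T(\xi)\le T+R,\qquad|\Delta(\xi)-Tq|\le R,\qquad A_p(\xi)\le\beta+\del.
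\]
\end{prop}

\begin{proof}
Let $e_j$ be the excess of $\gam_j$ relative to $p_j$, and let $E=\sup_j\int e_j\,ds<\infty$. Constants $C$ below do not depend on $\del$, $T$ or $j$.

\smallskip
\noindent{\bf Step 1. A base curve.}
Along a subsequence, the images of $\gam_j$ converge in the Hausdorff distance to a compact set. Let $a_1,\dots,a_N$ be a $\del$-net of this set. For large $j$, mark for each $i$ a time at which $\gam_j$ is within $\del$ of $a_i$. These times cut $\gam_j$ into at most $N+1$ pieces. Replace each piece by a curve with the same ends whose $A_p$ is within $\del/(N+1)$ of $d_p$, and append a segment to $y$. The resulting curve has $A_p$ at most
\[
A_{p_j}(\gam_j)+(N+1)\|d_{p_j}-d_p\|_\infty+\del+C|\gam_j(T_j)-y|.
\]
Doing this for one large $j$, we obtain a fixed curve $\xi_0$ with $A_p(\xi_0)\le\beta+2\del$. For all large $j$, every point of $\gam_j$ is within $3\del$ of a point of $\xi_0$.

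\smallskip
\noindent{\bf Step 2. Most arcs can be closed cheaply.}
For $I=[s,s']\subset[0,T_j]$, put
\[
c_j(I)=A_{p_j}(\gam_j|_I)+d_{p_j}(\gam_j(s'),\gam_j(s)).
\]
If $I\subset I'=[r,r']$, then $c_j(I)\le c_j(I')$. Indeed, one may go from $\gam_j(s')$ to $\gam_j(s)$ by following $\gam_j$ until time $r'$, returning to $\gam_j(r)$, and following $\gam_j$ until time $s$. We also have
\begin{equation}\label{cj}
c_j(I)\le\int_Ie_j+C_1|\gam_j(s')-\gam_j(s)|.
\end{equation}
Call $I$ \emph{expensive} if $c_j(I)>\del$.

Choose $m$ such that any $m$ points of $\T^n$ include two within distance $\del/(2C_1)$. Among $m$ consecutive members of a disjoint family of expensive intervals, two have left endpoints $s<s'$ with $C_1|\gam_j(s')-\gam_j(s)|\le\del/2$. The interval $[s,s']$ contains the first of these two, so it is expensive. By \eqref{cj}, $\int_s^{s'}e_j>\del/2$. Since $e_j\ge0$, a disjoint family of expensive intervals has at most $N'=m(1+2E/\del)$ members.

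Now fix $T>0$. Take a maximal disjoint family of expensive intervals of length at most $T$, and let $B_j\subset[0,T_j]$ be the closed $T$-neighborhood of their union. Then $B_j$ contains every expensive interval of length at most $T$, and $|B_j|\le3N'T$. By \eqref{excess},
\begin{equation}\label{Bj}
\int_{B_j}(1+|\dot\gam_j|)\,ds\le CN'T+E.
\end{equation}

\smallskip
\noindent{\bf Step 3. Insertion of loops.}
Apply Lemma \ref{lem:cut} with
\[
\lambda=T/T_j,\qquad f=\left(1,\ \dot\gam_j,\ \mathbf 1_{B_j}(1+|\dot\gam_j|)\right).
\]
We obtain at most $n+3$ intervals, of total length $T$ and total displacement $T\rho(\gam_j)$. The expensive ones among them lie in $B_j$. By \eqref{Bj}, the integral of $1+|\dot\gam_j|$ over these is at most $T(CN'T+E)/T_j$, which tends to $0$ as $j\to\infty$. Discard them. For large $j$, the remaining intervals have total length in $[T-1,T]$ and total displacement within $1$ of $Tq$.

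Each remaining interval $I=[s,s']$ satisfies $c_j(I)\le\del$, $|I|\le T$ and $\int_I|\dot\gam_j|\le CT+E$. If $j$ is large enough, depending on $T$, we therefore have
\[
A_p(\gam_j|_I)+d_p(\gam_j(s'),\gam_j(s))\le2\del.
\]
Using \eqref{return}, close $\gam_j|_I$ to a loop with $A_p\le3\del$. Insert this loop into $\xi_0$, going to it and back along segments of length at most $3\del$. After at most $n+3$ insertions, we have a curve $\xi$ with the same ends as $\xi_0$ and
\[
T-1\le T(\xi)\le T+R,\qquad|\Delta(\xi)-Tq|\le R,\qquad A_p(\xi)\le\beta+C\del.
\]
Here $R$ depends only on $n$, $\del$, $R_\del$ and $\xi_0$. It remains to replace $T$ by $T+1$ and $\del$ by $\del/C$, and to enlarge $R$.
\end{proof}

\begin{cor}\label{cor:curves}
Let $v=v(\cdot;p,Q)$ and $\del\in(0,1)$. There are $R$ and a finite set $Q'\subset Q$ such that, for all $y\in\T^n$ and $T>0$, some $q\in Q'$ and some curve $\xi$ ending at $y$ satisfy
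\[
T\le T(\xi)\le T+R,\qquad|\Delta(\xi)-Tq|\le R,\qquad A_p(\xi)\le v(y)+\del.
\]
Under {\rm (H4)}, one can take $T(\xi)=T$ for all large $T$, uniformly in $y$.
\end{cor}

\begin{proof}
For each point of a fine finite net of $\T^n$, apply Proposition \ref{prop:insert} to an optimal sequence whose mean velocities converge. Appending segments gives the first assertion.

For the second we use a time change, as in the study of large time behavior by Davini and Siconolfi \cite{DS}. Under (H4), $D_qL$ exists and is continuous. Take $\xi$ from the first assertion, applied with $\del/2$, and let $T\ge4$. By \eqref{excess}, there is $\Lambda$, independent of $y$ and $T$, such that $J=\{s:|\dot\xi(s)|\le\Lambda\}$ has $|J|\ge T/2$.

For $|\sigma|\le1/2$, let $\xi_\sigma$ be obtained from $\xi$ by stretching time by the factor $1+\sigma$ on $J$. It has the same ends and displacement as $\xi$, and duration $T(\xi)+\sigma|J|$. Moreover,
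\begin{align*}
A_p(\xi_\sigma)-A_p(\xi)&=\int_J\left[(1+\sigma)L\Big(\xi,\frac{\dot\xi}{1+\sigma}\Big)-L(\xi,\dot\xi)+\sigma\ol H(p)\right]ds\\
&=\sigma|J|\,(\alpha+r(\sigma)),
\end{align*}
where $\alpha$ does not depend on $\sigma$, and $|r(\sigma)|\le\omega(|\sigma|)$ for a modulus $\omega$ depending only on $L$ and $\Lambda$. By \eqref{dom}, the left side is at least $-C$. Taking $\sigma=\pm T^{-1/2}$ gives
\[
|\alpha|\le2CT^{-1/2}+\omega(T^{-1/2}).
\]
Now take $\sigma=(T-T(\xi))/|J|$. Then $T(\xi_\sigma)=T$, and $A_p$ changes by at most $R(|\alpha|+\omega(2R/T))$. This is less than $\del/2$ for large $T$.
\end{proof}

\begin{proof}[Proof of the upper bound \eqref{upper}]
Let $p=Du(x,t)$ and $\del\in(0,1)$. Take $q$ and $\xi$ from Corollary \ref{cor:curves} with $Q=Q(x,t)$, $y=x/\ep$ and $T(\xi)=T=t/\ep$. Then $|tq-\ep\Delta(\xi)|\le R\ep$. By Lemma \ref{lem:HL}, $Dg(x-tq)=p$ and $\ol L(q)=p\cdot q-\ol H(p)$. Since $q$ ranges over a finite set,
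\begin{equation}\label{test}
\begin{aligned}
u^\ep(x,t)&\le g(x-\ep\Delta(\xi))+\ep A(\xi)\\
&=g(x-tq)+p\cdot(tq-\ep\Delta(\xi))+\ep A(\xi)+o(\ep)\\
&=u(x,t)+\ep A_p(\xi)+o(\ep).
\end{aligned}
\end{equation}
As $A_p(\xi)\le v_{x,t}(x/\ep)+\del$ and $\del$ is arbitrary, \eqref{upper} follows.
\end{proof}

\begin{rem}\label{rem:limit}
Under (H4), $w_p(\cdot,s)\to v(\cdot;p,\partial\ol H(p))$ as $s\to\infty$. The bound on the lower limit follows from \eqref{rot}, and the bound on the upper limit from Corollary \ref{cor:curves}.
\end{rem}

\section{Proof of Theorem \ref{thm:convex}}\label{sec:convex}

Without (H4) the time change is not available. We use recurrence to obtain exact durations.

\begin{lem}\label{lem:exact}
Let $\ol H$ be differentiable at $p$, and let $\del>0$. There is $R$ such that, for all $y\in\T^n$ and $T\ge R$, some curve $\xi$ of duration $T$ ending at $y$ satisfies
\[
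|\Delta(\xi)-TD\ol H(p)|\le R,\qquad A_p(\xi)\le w_p(y,T)+\del.
\]
\end{lem}

\begin{proof}
We prove the statement with $9\del$ in place of $\del$. Put $q=D\ol H(p)$. Let $h_s(z,y)$ be the minimum of $A_p$ over curves of duration $s$ from $z$ to $y$. The function $h_1$ is continuous (see \cite{DS}), and
\[
h_{s+r}(z,y)=\min_a\{h_s(z,a)+h_r(a,y)\}.
\]
Hence $\{h_s\}_{s\ge2}$ is equicontinuous. It is bounded by comparison with $\phi_p$, and so it is precompact in $C(\T^n\times\T^n)$. Also,
\begin{equation}\label{nonexp}
\|h_{s+r}-h_{s'+r}\|_\infty\le\|h_s-h_{s'}\|_\infty\qquad\text{for }r>0.
\end{equation}

\noindent{\bf Step 1.} We claim that there are $N\in\N$ and $T_0\ge2$ such that each $\tau>0$ admits $m\in\{1,\dots,N\}$ with
\begin{equation}\label{ap}
\|h_{s+m\tau}-h_s\|_\infty\le3\del\qquad\text{for all }s\ge T_0.
\end{equation}
By precompactness, choose $N$ such that any $N+1$ members of the family include two within distance $\del$. Choose also $T_0$ such that $\|h_{T_0+r}-h_{T_0}\|_\infty\le\del$ for an unbounded set of $r>0$. By \eqref{nonexp}, $\|h_{s+r}-h_s\|_\infty\le\del$ for these $r$ and all $s\ge T_0$.

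Given $\tau$, consider $h_{2+i\tau}$ for $0\le i\le N$. By \eqref{nonexp}, there is $1\le m\le N$ with $\|h_{s'+m\tau}-h_{s'}\|_\infty\le\del$ for all large $s'$. Taking $s'=s+r$ and using the triangle inequality gives \eqref{ap}.

\smallskip
\noindent{\bf Step 2.} Let $a$ belong to the projected Aubry set $\cA_p$ (see Section \ref{sec:aubry}). There are loops at $a$ with durations tending to $\infty$ and $A_p\to0$. Their mean velocities tend to $q$ by \eqref{rot}. By Proposition \ref{prop:insert}, there is $R_1$ such that, for every $T>T_0+R_1$, some loop $\zeta$ at $a$ has a duration $\tau$ with
\[
s:=T-\tau\in[T_0,T_0+R_1],\qquad|\Delta(\zeta)-\tau q|\le R_1,\qquad A_p(\zeta)\le\del/N.
\]
Suppose that $z=a$ or $y=a$. Attach $m-1$ copies of $\zeta$ to a minimizer for $h_T(z,y)$. Together with \eqref{ap}, this gives
\[
h_s(z,y)\le h_{s+m\tau}(z,y)+3\del\le h_T(z,y)+\frac{(m-1)\del}N+3\del.
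\]
A minimizer for $h_s(z,y)$ has bounded displacement by \eqref{excess}. Attaching one copy of $\zeta$ to it, we obtain a curve $\xi$ of duration $T$ from $z$ to $y$ with
\[
A_p(\xi)\le h_T(z,y)+4\del,\qquad|\Delta(\xi)-Tq|\le R_2,
\]
where $R_2$ does not depend on $T$ or on the free end.

\smallskip
\noindent{\bf Step 3.} Suppose that the statement fails for each $R=j\in\N$, at some $y_j$ and $T_j\ge j$. Let $\gam_j$ be a minimizer for $w_p(y_j,T_j)$. Apply Lemma \ref{lem:aubry} to the middle thirds of these curves. Along a subsequence, $\gam_j(s_j)\to a\in\cA_p$ with $s_j\in[T_j/3,2T_j/3]$. By equicontinuity,
\[
w_p(y_j,T_j)\ge h_{s_j}(\gam_j(0),a)+h_{T_j-s_j}(a,y_j)-o(1).
\]
Apply Step 2 to both terms and concatenate. We get curves of duration $T_j$ ending at $y_j$ with $|\Delta-T_jq|\le2R_2$ and $A_p\le w_p(y_j,T_j)+8\del+o(1)$. For large $j$, this is a contradiction.
\end{proof}

\begin{lem}\label{lem:window}
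Let $S_0$ be the set of $p\in S$ such that, for every $K>0$,
\[
\lim_{T\to\infty}\ \sup_{y\in\T^n}\ \sup_{|p'-p|\le K/\sqrt T}|w_{p'}(y,T)-w_p(y,T)|=0.
\]
Then $\R^n\setminus S_0$ is a null set.
\end{lem}

\begin{proof}
The assertion is local in $p$, so the modification of $H$ in Section \ref{sec:set} is harmless. Let $P_{\del,R}$ be the set of differentiability points of $\ol H$ at which the conclusion of Lemma \ref{lem:exact} holds with the given $\del$ and $R$. By Tonelli's compactness and lower semicontinuity theorem, it is relatively closed in the set of differentiability points, and hence measurable. By Lemma \ref{lem:exact} and the theorems of Alexandrov and Lebesgue, almost every $p$ belongs to $S$ and is, for each rational $\del>0$, a density point of $P_{\del,R}$ for some $R\in\N$. We show that such a $p$ lies in $S_0$.

Let $T_j\to\infty$ and $y_j\in\T^n$. For $z\in\R^n$, set
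\begin{align*}
f_j(z)&=w_{p+z/\sqrt{T_j}}(y_j,T_j),\\
F_j(z)&=T_j\left[\ol H\big(p+z/\sqrt{T_j}\big)-\ol H(p)\right]-\sqrt{T_j}\,D\ol H(p)\cdot z.
\end{align*}
The convex functions $F_j$ converge locally uniformly to $F(z)=\frac12D^2\ol H(p)z\cdot z$. The functions $f_j-F_j$ are infima of affine functions, and they are locally uniformly bounded. So a subsequence of $f_j$ converges locally uniformly to some $f$. It suffices to show that $f$ is constant.

Fix $z,z'\in\R^n$ and a rational $\del>0$. By density, there are $z_j\to z$ with $p_j=p+z_j/\sqrt{T_j}\in P_{\del,R}$. Use the curve given by Lemma \ref{lem:exact} for $(p_j,y_j,T_j)$ as a competitor for $f_j(z')$. This gives
\[
f_j(z')\le f_j(z_j)+\del+\frac{R|z'-z_j|}{\sqrt{T_j}}+F_j(z')-F_j(z_j)-DF_j(z_j)\cdot(z'-z_j).
\]
By convexity, $DF_j(z_j)\to DF(z)$. Letting $j\to\infty$ and then $\del\to0$, we get $f(z')-f(z)\le F(z'-z)$. Since $z$ and $z'$ are arbitrary, $|f(z')-f(z)|\le C|z'-z|^2$, and $f$ is constant.
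\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
By Lemma \ref{lem:HL}, $Q(x,t)=\{D\ol H(p)\}$. Using the curves of Lemma \ref{lem:exact} in \eqref{test} gives the inequality $\le$ in \eqref{expansion2}.

For the opposite inequality, note that $u(\cdot,t)$ is Lipschitz and has a second order expansion at $x$. So there is $K>0$ with
\[
u(x+\eta,t)\ge u(x,t)+p\cdot\eta-\frac K2|\eta|^2\qquad\text{for all }\eta\in\R^n.
\]
Let $\gam$ be a minimizer in \eqref{oc}, and let $q=\rho(\gam)$. By \eqref{HL} at $x+\eta$,
\[
g(x-tq)\ge u(x,t)+p\cdot\eta-\frac K2|\eta|^2-t\ol L(q+\eta/t).
\]
Choose $\eta$ maximizing the right side. Then $p'=p-K\eta$ belongs to $\partial\ol L(q+\eta/t)$, and the inequality becomes
\[
g(x-tq)\ge u(x,t)+\frac{|p'-p|^2}{2K}-tp'\cdot q+t\ol H(p').
\]
Adding $\ep A(\gam)$, we find
\[
u^\ep(x,t)\ge u(x,t)+\frac{|p'-p|^2}{2K}+\ep w_{p'}\left(\frac x\ep,\frac t\ep\right).
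\]
As $q$ is bounded independently of $\ep$, so are $\eta$, $p'$ and $w_{p'}$. The upper bound already proved then forces $|p'-p|\le C\sqrt\ep$. Since $p\in S_0$, we may replace $w_{p'}$ by $w_p+o(1)$.
\end{proof}

\section{Proof of Theorem \ref{thm:3d}}\label{sec:3d}

In this section we assume the hypotheses of Theorem \ref{thm:3d}. Let $h=\liminf_{s\to\infty}h_s\ge d_p$ be the Peierls barrier. We use the following result of Fathi, Figalli and Rifford \cite[Theorem 1.1]{FFR}, applied to $H(y,p+\cdot)$: for a $C^{3,1}$ Tonelli Hamiltonian in dimension at most three, the set $\cA_p$ has zero one-dimensional Hausdorff measure for the semidistance $h(a,b)+h(b,a)$. Conditions of this kind are known to imply semicontinuity of Aubry sets \cite{Be}, and the next lemma is in the same spirit.

\begin{lem}\label{lem:dcont}
If $p_j\to p$, then $d_{p_j}\to d_p$ uniformly.
\end{lem}

\begin{proof}
These functions are equi-Lipschitz. Fix $a$, and let $\psi$ be the uniform limit of a subsequence of $d_{p_j}(a,\cdot)$. It suffices to show that $\chi=d_p(a,\cdot)-\psi$ vanishes.

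Passing to the limit along each fixed curve gives $\psi(z')-\psi(z)\le d_p(z,z')$. Therefore $\chi\ge0=\chi(a)$, and
\[
|\chi(z)-\chi(z')|\le d_p(z,z')+d_p(z',z).
\]
By the result just quoted, the compact set $\chi(\cA_p)\subset\R$ is null.

Suppose that $\chi(b)>0$. Choose $0<\alpha<\alpha'<\chi(b)$ with $[\alpha,\alpha']\cap\chi(\cA_p)=\emptyset$. Take a curve from $a$ to $b$ with $A_{p_j}\le d_{p_j}(a,b)+1/j$. It has a subarc $\zeta_j$ contained in $\chi^{-1}([\alpha,\alpha'])$, from $a_j$ to $b_j$, with $\chi(a_j)=\alpha$ and $\chi(b_j)=\alpha'$. By the triangle inequality,
\[
A_{p_j}(\zeta_j)\le d_{p_j}(a,b_j)-d_{p_j}(a,a_j)+1/j=\psi(b_j)-\psi(a_j)+o(1).
\]
The arcs $\zeta_j$ stay away from $\cA_p$, so their durations are bounded by Lemma \ref{lem:aubry}. Their displacements are then bounded by \eqref{excess}. Thus $A_p(\zeta_j)=A_{p_j}(\zeta_j)+o(1)$, and
\[
d_p(a,b_j)-d_p(a,a_j)\le A_p(\zeta_j)\le\psi(b_j)-\psi(a_j)+o(1).
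\]
This says that $\alpha'-\alpha\le o(1)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3d}]
Let $p=Du(x,t)$. In view of \eqref{upper}, we only have to prove \eqref{goal}. Take $\ep_j$, $y$, $\gam_j$ and $q_j$ as in the proof of \eqref{lower}. Passing to a subsequence, we may assume that the lower limit in \eqref{goal} is a limit and that $q_j\to q\in Q(x,t)$.

We claim that $Du(x',s')\to p$ whenever differentiability points $(x',s')$, with $s'>0$, tend to a point $(x-(t-s)q,s)$ with $0\le s\le t$. By Lemma \ref{lem:HL}, $Du(x',s')=Dg(x'-s'q')$ for $q'\in Q(x',s')$, and these $q'$ are bounded. Let $q_*$ be one of their limit points, and put $z=x-(t-s)q-sq_*$. Then
\[
g(z)+s\ol L(q_*)=u(x-(t-s)q,s)=u(x,t)-(t-s)\ol L(q).
\]
By convexity of $\ol L$, we get $(x-z)/t\in Q(x,t)$, and so $Dg(z)=p$. The claim follows from the continuity of $Dg$.

By Fubini's theorem, there are $|\eta_j|\le\ep_j^2$ such that $u$ is differentiable at $(x+\eta_j-(t-s)q_j,s)$ for almost every $s\in(0,t)$. Along this line,
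\[
u(x+\eta_j,t)-g(x+\eta_j-tq_j)=\int_0^t\left[Du\cdot q_j-\ol H(Du)\right]ds.
\]
Let $p_j$ be the value of $Du$ at a point where the integrand is at least its mean. The claim gives $p_j\to p$, and
\[
u(x,t)\le g(x-tq_j)+t\,[p_j\cdot q_j-\ol H(p_j)]+2M\ep_j^2.
\]
Consequently,
\[
\frac{u^{\ep_j}(x,t)-u(x,t)}{\ep_j}\ge A_{p_j}(\gam_j)-2M\ep_j.
\]
By \eqref{upper} and \eqref{dom}, we may assume that $A_{p_j}(\gam_j)\to\beta\in\R$. By Lemma \ref{lem:dcont}, Proposition \ref{prop:insert} applies. For each $\del>0$, letting $T\to\infty$ there gives an admissible sequence for $y$ with $A_p\le\beta+\del$. Hence $v_{x,t}(y)\le\beta$, and \eqref{goal} follows.
\end{proof}

\section{Examples: why the classical ansatz must be modified}\label{sec:ex}

\subsection{The corrector is not determined by $Du$}

\begin{prop}
Let $n=2$ and
\[
H(y,p)=\tfrac12|p|^2+p_1\cos2\pi y_2-\tfrac12\sin^22\pi y_2.
\]
Let $g=g(x_1)\ge0$ be smooth, bounded and Lipschitz, with $\{g=0\}=\{|x_1|\le1\}$. Then $u(x,2)=0$ for $|x_1|<3$, and
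\[
u^\ep(x,2)=\frac\ep{2\pi}\left(1\mp\cos\frac{2\pi x_2}\ep\right)+o(\ep)\qquad\text{for }1<\pm x_1<3.
\]
\end{prop}

The two correctors belong to the same momentum $p=0$, and they do not differ by a constant.

\begin{proof}
Let $e_1=(1,0)$ and $I=[-1,1]\times\{0\}$. We have
\[
L(y,q)=\tfrac12|q-e_1\cos2\pi y_2|^2+\tfrac12\sin^22\pi y_2.
\]
Motion along $\{y_2=0\}$ with velocity $e_1$ has zero action, and so does motion along $\{y_2=1/2\}$ with velocity $-e_1$. By Jensen's inequality, $\ol L(q)\ge\frac12\dist(q,I)^2$. Hence $\{\ol L=0\}=I$, $\ol H(0)=0$ and $A_0=A$. For $|x_1|<3$, we get $u(x,2)=0$ and
\[
Q(x,2)=\{q\in I:\ |x_1-2q_1|\le1\}.
\]

Let $1<x_1<3$, so that $e_1\in Q(x,2)$ and $-e_1\notin Q(x,2)$. Put $m(y)=(1-\cos2\pi y_2)/(2\pi)$, and note that $L(\gam,\dot\gam)\ge|(m\circ\gam)'|$. If long curves of bounded action stay away from $\{y_2=0\}$, then their mean velocities tend to $-e_1$. An optimal sequence must therefore approach $\{y_2=0\}$, and so $v_{x,2}\ge m$.

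Conversely, run along $\{y_2=0\}$ for a long time and leave it by a short segment. Then follow $\dot\gam=(\cos2\pi\gam_2,\sin2\pi\gam_2)$, along which $L=(m\circ\gam)'$. This gives $v_{x,2}\le m$ on a dense set, and hence everywhere. The case $-3<x_1<-1$ is symmetric, and Theorem \ref{thm:3d} completes the proof.
\end{proof}

\subsection{The role of (H4) and (G)}
Let $n=1$, $t=1$ and $f(y)=\cos2\pi y$. If $H(y,p)=H_0(p+f'(y))$, then $u^\ep+\ep f(\cdot/\ep)$ solves $w_t+H_0(w_x)=0$ and is given by the Hopf-Lax formula. We use $\ep=|x|/k$ with $k\in\N$ and $x\ne0$. Then $x/\ep\in\Z$, so \eqref{expansion} would force $(u^\ep-u)(x,1)/\ep$ to converge.

\smallskip
\noindent{\bf Without (H4).} Let $H_0(p)=|p|$, and let $g$ be smooth with $g(z)=z$ on $[-2,2]$. For $|x|<1$ and small $\ep$,
\[
\frac{u^\ep(x,1)-u(x,1)}\ep=F\Big(\frac{x-1}\ep\Big)-f\Big(\frac x\ep\Big),\qquad F(s)=\min_{r\ge0}\{r+f(s+r)\}.
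\]
The function $F$ is continuous, periodic and not constant. So the quotient has no limit along $\ep=|x|/k$ when $x$ is irrational.

\smallskip
\noindent{\bf Without (G).} Let $H_0(p)=p^2/2$. Take $g$ bounded and Lipschitz with $g(z)\ge\min\{1,2|z|\}$, and with $g(z)=c(|z|)|z|$ near $0$, where $c(r)=6+4\sin\log|\log r|$. For $|x|<1$, we have $g(z)-xz+z^2/2\ge\min\{|z|,1/2\}$. Thus $u(x,1)=x^2/2$, and the minimizing points for $u^\ep(x,1)$ are $O(\ep)$. It follows that
\[
\frac{u^\ep(x,1)-u(x,1)}\ep=\min_{r\in\R}\{c(\ep)|r|-xr+f(r)\}-f\Big(\frac x\ep\Big)+o(1).
\]
The minimum equals $1$ when $c=10$, and it is at most $0$ when $c=2$. Both values of $c$ are limit points of $c(|x|/k)$. So \eqref{expansion} fails whenever $0<|x|<1$.

\section{Appendix}

\subsection{Cutting a curve}
Stromquist and Woodall \cite{SW} proved the following. Given $k$ nonatomic probability measures on an interval and $\lambda\in[0,1]$, there is a union of at most $k$ intervals that has measure $\lambda$ for each of them. For $\lambda=1/2$, the consequence below is essentially the lemma used in \cite{Bu,TY}.

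\begin{lem}\label{lem:cut}
Let $f\in L^1([0,T];\R^m)$ and $\lambda\in[0,1]$. There is a union $J$ of at most $m+1$ disjoint closed intervals with $\int_Jf=\lambda\int_0^Tf$.
\end{lem}

\begin{proof}
Apply the theorem to the normalizations of the $m+1$ positive densities $1+|f|$ and $1+|f|+f_i$, $1\le i\le m$, and subtract.
\end{proof}

\subsection{Volume along backward characteristics}
The next lemma is a version of the Jacobian estimate for displacement interpolation in optimal transport, which goes back to McCann \cite{Mc}.

\begin{lem}\label{lem:jac}
Let $\tilde\ell$ be smooth and superlinear with $D^2\tilde\ell>0$, and let $\tilde u(x)=\min_q\{g(x-tq)+t\tilde\ell(q)\}$. The minimizer $q(x)$ is unique for almost every $x$. For $0<s<t$, the map $\Phi_s(x)=x-(t-s)q(x)$ satisfies
\[
|\Phi_s^{-1}(B)|\le(t/s)^n|B|\qquad\text{for all Borel sets }B\subset\R^n.
\]
\end{lem}

\begin{proof}
Minimizers are bounded. For a minimizer $q$ at $x$, we have
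\[
\tilde u(x+\eta)\le g(x-tq)+t\tilde\ell(q+\eta/t),
\]
with equality at $\eta=0$. So $\tilde u$ is semiconcave, and $q(x)=(D\tilde\ell)^{-1}(D\tilde u(x))$ wherever $D\tilde u$ exists. By Alexandrov's theorem, $D\tilde u$ is differentiable relative to its domain almost everywhere, and there $D^2\tilde u\le t^{-1}D^2\tilde\ell(q)$. Therefore
\[
D\Phi_s=I-(t-s)\,[D^2\tilde\ell(q)]^{-1}D^2\tilde u
\]
has real eigenvalues, all at least $s/t$.

Next, $\Phi_s$ is injective. Suppose that $\Phi_s(x)=\Phi_s(x')$, with minimizers $q\ne q'$. Use $((t-s)q+sq')/t$ as a competitor at $x$, and $((t-s)q'+sq)/t$ at $x'$. This exchanges the two arguments of $g$ and, by strict convexity, lowers the sum of the two costs. That is impossible, so $q=q'$ and $x=x'$. The area formula for injective, approximately differentiable maps \cite[Section 5.5]{AGS} now gives the estimate.
\end{proof}

\subsection{The Aubry set}\label{sec:aubry}
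The projected Aubry set $\cA_p$ consists of the points $a\in\T^n$ at which there are loops with durations tending to $\infty$ and $A_p\to0$. It is compact. We include the proof of the following standard fact.

\begin{lem}\label{lem:aubry}
Suppose that $p_j\to p$, $T(\gam_j)\to\infty$ and $\sup_jA_{p_j}(\gam_j)<\infty$. Along a subsequence, some points of $\gam_j$ converge to a point of $\cA_p$.
\end{lem}

\begin{proof}
Fix $k\in\N$, and choose $m$ such that any $m$ points of $\T^n$ include two within distance $1/k$. By \eqref{excess}, for large $j$ there is an interval of length $km$ on which the excess of $\gam_j$ has integral at most $1/k$. Sample this interval at steps of length $k$. We find a subarc with duration in $[k,km]$ whose ends are within $1/k$ of each other. Its $A_{p_j}$ is at most $C/k$, and its displacement is bounded independently of $j$. So its $A_p$ is at most $2C/k$ if $j=j(k)$ is large.

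Let $a$ be a limit point of the ends of these arcs as $k\to\infty$. Joining both ends to $a$ by segments shows that $a\in\cA_p$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}, 2nd ed., Birkh\"auser, 2008.

\bibitem{Be} P. Bernard, \emph{On the Conley decomposition of Mather sets}, Rev. Mat. Iberoam. 26 (2010), 115--132.

\bibitem{Bu} D. Burago, \emph{Periodic metrics}, Adv. Soviet Math. 9 (1992), 205--210.

\bibitem{CDI} I. Capuzzo-Dolcetta, H. Ishii, \emph{On the rate of convergence in homogenization of Hamilton-Jacobi equations}, Indiana Univ. Math. J. 50 (2001), 1113--1129.

\bibitem{Co} W. Cooperman, \emph{A near-optimal rate of periodic homogenization for convex Hamilton-Jacobi equations}, arXiv:2110.09430.

\bibitem{DS} A. Davini, A. Siconolfi, \emph{A generalized dynamical approach to the large time behavior of solutions of Hamilton-Jacobi equations}, SIAM J. Math. Anal. 38 (2006), 478--502.

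\bibitem{DEHZ} Z. Ding, I. Ekren, Y. Han, A. Zitridis, \emph{Quantitative homogenization of convex Hamilton-Jacobi equations in the Wasserstein space}, arXiv:2606.22103.

\bibitem{FFR} A. Fathi, A. Figalli, L. Rifford, \emph{On the Hausdorff dimension of the Mather quotient}, Comm. Pure Appl. Math. 62 (2009), 445--500.

\bibitem{HJ} Y. Han, J. Jang, \emph{Rate of convergence in periodic homogenization for convex Hamilton-Jacobi equations with multiscales}, arXiv:2303.05738.

\bibitem{KL} S. Kim, K.-A. Lee, \emph{Higher order convergence rates in theory of homogenization III: viscous Hamilton-Jacobi equations}, arXiv:1710.04777.

\bibitem{LPV} P.-L. Lions, G. Papanicolaou, S. R. S. Varadhan, \emph{Homogenization of Hamilton-Jacobi equations}, unpublished, 1987.

\bibitem{LTY} Z. Liu, H. V. Tran, Y. Yu, \emph{Sharp global and almost everywhere convergence rates for periodic homogenization of viscous quadratic Hamilton-Jacobi equations}, arXiv:2604.19948.

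\bibitem{Mc} R. J. McCann, \emph{A convexity principle for interacting gases}, Adv. Math. 128 (1997), 153--179.

\bibitem{MNT} H. Mitake, P. Ni, H. V. Tran, \emph{Quantitative homogenization of convex Hamilton-Jacobi equations with $u/\ep$-periodic Hamiltonians}, arXiv:2507.00663.

\bibitem{MTY} H. Mitake, H. V. Tran, Y. Yu, \emph{Rate of convergence in periodic homogenization of Hamilton-Jacobi equations: the convex setting}, Arch. Ration. Mech. Anal. 233 (2019), 901--934.

\bibitem{SW} W. Stromquist, D. R. Woodall, \emph{Sets on which several measures agree}, J. Math. Anal. Appl. 108 (1985), 241--248.

\bibitem{Tr} H. V. Tran, \emph{Hamilton-Jacobi Equations: Theory and Applications}, Graduate Studies in Mathematics 213, Amer. Math. Soc., 2021.

\bibitem{TY} H. V. Tran, Y. Yu, \emph{Optimal convergence rate for periodic homogenization of convex Hamilton-Jacobi equations}, arXiv:2112.06896.

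\end{thebibliography}

\end{document}
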